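\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Differentiability spaces with Heisenberg tangents]{Metric rectifiability of differentiability spaces with Heisenberg tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}
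\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{questions}{Questions}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
A metric measure space is $\He^n$-rectifiable if almost all of it is covered by bilipschitz images of subsets of the Heisenberg group $\He^n$. Earlier criteria for this property start either from a rate of convergence to the tangents (Le Donne--Young, Di Donato--F\"assler--Orponen), or from a Lipschitz map into $\He^n$ given in advance (Antonelli--Le Donne--Merlo).

We assume neither. Let $X$ be a doubling space with positive and finite upper $(2n+2)$-density, whose measured tangent at almost every point is $\He^n$. We prove that $X$ is $\He^n$-rectifiable if and only if it is a Lipschitz differentiability space of dimension $2n$. When the tangents are sub-Riemannian, this condition follows from the measure contraction property.

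The proof has two ingredients: a Reifenberg theorem for metric spaces modelled on $\He^n$, and a Coulomb gauge for the coordinates that it produces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topic of this paper is the construction of bilipschitz maps between subsets of a metric space and subsets of the Heisenberg group $\He^n=(\R^{2n}\times\R,\cdot)$, where
\[
(z,t)\cdot(z',t')=\left(z+z',t+t'+\tfrac12\omega(z,z')\right),\qquad \omega(z,z')=\sum_{i=1}^n (z_iz'_{n+i}-z_{n+i}z'_i).
\]
A \emph{homogeneous distance} on $\He^n$ is a left-invariant distance which the dilations $\delta_r(z,t)=(rz,r^2t)$ multiply by $r$. The Kor\'anyi distance and the sub-Riemannian distances are examples. All homogeneous distances are bilipschitz equivalent, and have Hausdorff dimension $Q:=2n+2$.

Throughout, $(X,d_X,\mu)$ is a complete separable metric space with a Borel measure which is \emph{doubling}: $0<\mu(B(x,2r))\leq C\mu(B(x,r))<\infty$ for $x\in X$ and $0<r\leq 1$. For a Carnot group $G$, the space $X$ is \emph{$G$-rectifiable} if $\mu$ almost all of it is covered by countably many bilipschitz images of compact subsets of $G$. This is the bilipschitz version of a notion due to Pauls \cite{Pauls}. We will compare it with the following notion of Cheeger \cite{Cheeger}.

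\begin{definition}
A \emph{chart of dimension $k$} is a Borel set $U\subset X$ together with a Lipschitz map $\pi\colon X\to\R^k$, such that every Lipschitz function $f\colon X\to\R$ has, at $\mu$ almost every $x\in U$, a unique $Df(x)\in\R^k$ with
\[
f(y)-f(x)=Df(x)\cdot(\pi(y)-\pi(x))+o(d_X(x,y)).
\]
If countably many charts (of dimension $k$) cover almost all of $X$, then $X$ is a \emph{differentiability space} (\emph{of dimension $k$}).
\end{definition}

Every doubling space with a Poincar\'e inequality is a differentiability space \cite{Cheeger}. The group $\He^n$ is one of dimension $2n$, with the chart $(z,t)\mapsto z$.

For $G=\R^k$, rectifiability is well understood. If $\mu$ has positive lower and finite upper $k$-density, then Bate and Li \cite{BL} proved that $X$ is $\R^k$-rectifiable if and only if it is a differentiability space of dimension $k$. Bate \cite{Bate22} proved that this happens if and only if almost all tangents of $X$ are $k$-dimensional normed spaces.

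For non-abelian $G$, two kinds of results are available. In the first kind, $X$ converges to its tangents at a definite rate. Le Donne and Young \cite{LDY} proved that an equiregular sub-Riemannian manifold whose tangent is almost everywhere isomorphic to $G$ is $G$-rectifiable. Di Donato, F\"assler, and Orponen \cite{DFO} developed their method into a criterion for general metric spaces, and applied it to hypersurfaces in $\He^n$ with H\"older continuous horizontal normal. The criterion asks for compatible approximations of $X$ by $G$, with error $r^{1+\alpha}$ at scale $r$. The errors are absorbed in the gaps of a fat Cantor set, and for this they need to be summable over the scales.

In the second kind, a map into $G$ is part of the hypotheses. Antonelli, Le Donne, and Merlo \cite{ALM} extended the theorem of Bate and Li to Carnot groups, for spaces which have Lipschitz charts \emph{with values in $G$}. They also posed a conjecture linking $G$-rectifiability to the uniqueness of measured tangents, and pointed out a basic obstacle: Lipschitz maps into $G$ need not extend. Indeed, such maps are hard to find at all. The $t$-coordinate of a Lipschitz map into $\He^n$ has to record the symplectic area swept out by the other $2n$ coordinates, at every scale.

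Our main result produces these maps with no rate of convergence, starting from real-valued functions alone. The standing hypotheses are that, at $\mu$ almost every $x\in X$,
\begin{itemize}
\item[(T)] the spaces $(X,d_X/r,\mu/\mu(B(x,r)),x)$ converge as $r\to0$, in the pointed measured Gromov--Hausdorff sense, to $\He^n$ with a homogeneous distance $d_x$ and a Haar measure;
\item[(D)] $0<\limsup_{r\to0}r^{-Q}\mu(B(x,r))<\infty$.
\end{itemize}

\begin{thm}\label{main}
Let $n\geq1$, and assume \textup{(T)} and \textup{(D)}. Then $X$ is $\He^n$-rectifiable if and only if $X$ is a differentiability space of dimension $2n$.
\end{thm}

\begin{remark}
The distance $d_x$ may depend on $x$, and no lower density bound is assumed. Hypothesis (T) cannot be omitted: for $n\geq2$, the group $\He^{n-1}\times\R^2$ is a $Q$-regular differentiability space of dimension $2n$, but it is not $\He^n$-rectifiable, by Pansu's theorem \cite{Pansu}. Under (T), no chart has dimension above $2n$, see Section \ref{s:prelim}. So, a space with (T), (D), and a Poincar\'e inequality is $\He^n$-rectifiable exactly when its charts have the largest possible dimension.
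\end{remark}

The dimension can be computed under a curvature bound. The \emph{measure contraction property} $\mathrm{MCP}(K,N)$ \cite{Ohta} is a synthetic lower Ricci curvature bound which holds in $\He^n$ \cite{Juillet}. The $\R^k$-rectifiability of spaces with unique tangents and synthetic curvature bounds is studied in \cite{MMR}. Here is a Heisenberg counterpart:

\begin{thm}\label{mainMCP}
Let $X$ satisfy $\mathrm{MCP}(K,N)$ for some $K\in\R$ and $N<\infty$. Assume \textup{(D)}, and assume \textup{(T)} with sub-Riemannian distances $d_x$. Then $X$ is $\He^n$-rectifiable.
\end{thm}

We do not claim that (T) and (D) alone imply rectifiability. Nor do we treat the vertical hyperplanes which serve as models in \cite{DFO}, since our proof relies on the stability of contact structures. We record two problems:

\begin{questions}
If $X$ satisfies \textup{(T)}, \textup{(D)}, and a Poincar\'e inequality, must its charts have dimension $2n$? For which other Carnot groups does Theorem \ref{main} hold?
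\end{questions}

\subsection{A Reifenberg theorem modelled on $\He^n$}
The first step in the proof is a statement about metric spaces, with no measure involved. Fix a homogeneous distance $d$ on $\He^n$.

\begin{definition}\label{d:approx}
A \emph{$\kappa$-approximation at $(x,r)$} is a Borel map $\varphi\colon B(x,r/\kappa)\to\He^n$ with $\varphi(x)=0$, whose image is $\kappa$-dense in $B(0,1/(2\kappa))$, and which satisfies
\[
|d(\varphi(y),\varphi(y'))-d_X(y,y')/r|\leq\kappa,\qquad y,y'\in B(x,r/\kappa).
\]
\end{definition}

\begin{thm}\label{reifenberg}
For every $0<\alpha<1$ there is $\kappa>0$ with the following property. If a complete metric space has $\kappa$-approximations at $(x,r)$ for all $x\in B(x_0,2)$ and $0<r\leq1$, then there is a map $F\colon B(x_0,2)\to\He^n$ whose image contains $B(0,1)$, and such that
\[
d_X(x,y)^{1/\alpha}\lesssim d(F(x),F(y))\lesssim d_X(x,y)^\alpha,\qquad x,y\in B(x_0,2).
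\]
\end{thm}

With $\R^k$ in place of $\He^n$, this is due to Cheeger and Colding \cite[Appendix 1]{CC}; see also \cite{DT,GV}. Like them, we correct the map one scale at a time. The new point is to keep it close to a contact map, which we do by Moser's proof of Gray's stability theorem.

The map $F$ is usually not bilipschitz on any set of positive measure, since its distortion is an infinite product of matrices near the identity. But we are free to compose $F$ with contact maps of $\He^n$. We use this freedom to make the chart $\pi$, written in the new coordinates, nearly curl-free. This is analogous to the Coulomb gauge of Uhlenbeck \cite{Uh}. The differentiability of Lipschitz functions then gives a second equation, of divergence form. Together, the two equations yield a Korn-type inequality, in the spirit of the estimates for Rumin's complex \cite{Rumin}, which bounds the distortion in $L^2$. All errors enter this inequality once, rather than once per scale. This is why no rate is needed.

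Theorem \ref{reifenberg} is proved in Section \ref{s:reif} and Appendix \ref{a:interp}. In Section \ref{s:diff} and Appendix \ref{a:linear}, we reduce Theorem \ref{main} to a statement at unit scale. The gauge is chosen in Section \ref{s:gauge}, and the proofs of Theorems \ref{main} and \ref{mainMCP} are completed in Section \ref{s:proof}.

\subsection{Notations}
Balls are closed. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ depends only on $n$, $d$, and the data fixed in the section at hand. The symbol $|\cdot|$ denotes both the Euclidean norm and Lebesgue measure, and $z(p)\in\R^{2n}$ is the first component of $p\in\He^n$. Finally, $\Lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/d_X(x,y)$.

\section{Proof of the Reifenberg theorem}\label{s:reif}

\subsection{Definitions and preliminaries}
Let $Z_1,\ldots,Z_{2n}$ be the left-invariant vector fields extending the standard basis $e_1,\ldots,e_{2n}$ of $\R^{2n}$, and let $T=\partial_t$. Define the matrix $J$ by $\omega(z,z')=Jz\cdot z'$. Then $[Z_i,Z_j]=\omega(e_i,e_j)T$. We write $\nabla=(Z_1,\ldots,Z_{2n})$ and $\Delta=\sum Z_i^2$. For $u\colon\He^n\to\R^{2n}$, we put
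\[
\nabla u:=(Z_ju_i)_{i,j},\qquad \dv u:=\tr\nabla u,\qquad \curl u:=\dv(Ju).
\]
A function on $\He^n$ is called \emph{linear} if it has the form $p\mapsto b+Bz(p)$.

Let $\theta=dt-\frac12\omega(z,dz)$. A diffeomorphism $\Theta$ is \emph{contact} if $\Theta^*\theta$ is a multiple of $\theta$. Its horizontal differential $L(\Theta):=\nabla(z\circ\Theta)$ obeys the chain rule, and multiplies $\omega$ by a scalar. An \emph{affine map} is a map $A(z,t)=q\cdot(Lz,ct)$ with $L^*\omega=c\omega$ and $c\neq0$. Such maps are contact, they are affine in the Euclidean sense, and $L(A)=L$, $|\det L|=|c|^n$, $\operatorname{Jac}A=|c|^{n+1}$. If $L$ is close to $I$, then $A$ is bilipschitz with constant close to $1$. The \emph{tangent map} of a contact map $\Theta$ at $p$ is the affine map with the same value and horizontal differential at $p$.

We need three more facts.
\begin{itemize}
\item[(H1)] Every isometry of $(\He^n,d)$ is affine, with $c=\pm1$.
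\item[(H2)] If $q\in B(p,r)$, then $|g(q)-g(p)-\nabla g(p)(z(q)-z(p))|\lesssim r^2\sup_{B(p,Cr)}|\nabla^2g|$.
\item[(H3)] If $\Theta$ is contact, $\Theta(0)=0$, and $|L(\Theta)-I|\leq\sigma\leq 1$ on $B(0,C)$, then $|\Theta(q)-q|\lesssim\sigma$ and $d(\Theta(q),q)\lesssim\sqrt\sigma$ on $B(0,1)$.
\end{itemize}
For (H1), Kivioja and Le Donne \cite{KL} show that an isometry fixing $0$ is an automorphism, so it has the form $(z,t)\mapsto(Lz,ct+b\cdot z)$. Testing on $\delta_r(z,0)$ with $r\to0$ gives $b=0$. These isometries form a compact group, so $c=\pm1$. Facts (H2) and (H3) follow by integrating along horizontal curves.

In this section, $o(1)$ denotes a quantity which tends to zero as $\kappa\to0$, uniformly once the radius $R$ below is fixed.

\begin{lemma}\label{l:transition}
Let $\varphi,\varphi'$ be $\kappa$-approximations at $(x,r)$ and $(x',r')$, where $d_X(x,x')\leq Rr$ and $r/R\leq r'\leq r$. Then there is a map $\tau$, the composition of an isometry with $\delta_{r'/r}$, such that $\varphi=\tau\circ\varphi'+o(1)$ on $B(x,Rr)$.
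\end{lemma}
\begin{proof}
Otherwise, take counterexamples with $\kappa\to0$. The correspondences $\delta_{r'/r}\varphi'(y)\mapsto\varphi(y)$ subconverge, locally uniformly, to a surjective isometry of $\He^n$. This is a contradiction.
\end{proof}

We call $\tau$ a \emph{transition map} from $\varphi'$ to $\varphi$. The next lemma, proved in Appendix \ref{a:interp}, turns discrete data into a contact map in a way that does not depend on coordinates.

\begin{lemma}\label{l:interp}
There are $s_0,\sigma_0>0$, and a rule which assigns a partially defined map $\calT_{a,b}$ of $\He^n$ to each finite family of pairs $(a_i,b_i)\in\He^n\times\He^n$, with the following properties.
\begin{itemize}
\item[(i)] $\calT_{a,b}(p)$ depends only on the pairs with $a_i\in B(p,3)$. If $\tau$ is an isometry and $A$ is affine, then $\calT_{\tau a,Ab}(\tau p)=A\calT_{a,b}(p)$.
\item[(ii)] Assume that the points $a_i\in B(0,20)$ are $s_0/2$-separated and $2s_0$-dense in $B(0,19)$, and $|b_i-a_i|\leq\sigma\leq\sigma_0$. Then $\calT_{a,b}$ is defined and contact on $B(0,15)$, and $\|\calT_{a,b}-\id\|_{C^2}\lesssim\sigma$ there.
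\item[(iii)] If also $|a_i'-a_i|\leq\sigma'\leq\sigma_0$, then $|\calT_{a',b}-\calT_{a,b}|\lesssim\sigma'$ on $B(0,15)$.
\end{itemize}
\end{lemma}

\subsection{Construction of coordinates}
For Theorem \ref{main}, we need a version of Theorem \ref{reifenberg} for sets with holes.

\begin{proposition}\label{p:coord}
Let $x_0\in E\subset B(x_0,200)$, and let $\varphi_{x,r}$ be $\kappa$-approximations at $(x,r)$ for $x\in E$ and $0<r\leq1$. If $\kappa$ is small, there are a continuous map $F\colon E\to\He^n$ and affine maps $A_{x,r}$, with $A_{x_0,1}=\id$, such that the following holds for every fixed $R$.
\begin{itemize}
\item[(a)] $A_{x,r}^{-1}\circ F=\varphi_{x,r}+o(1)$ on $E\cap B(x,Rr)$.
\item[(b)] If $x'\in E\cap B(x,Rr)$ and $r/R\leq r'\leq r$, then $A_{x,r}^{-1}A_{x',r'}=\tau+o(1)$ on $B(0,R)$, where $\tau$ is a transition map from $\varphi_{x',r'}$ to $\varphi_{x,r}$.
\end{itemize}
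\end{proposition}

\begin{proof}
Let $\lambda>0$ be a small constant, and write $\varphi_x^k=\varphi_{x,\lambda^k}$. We construct maps $F_k$ on $\bigcup_{x\in E}B(x,10\lambda^k)$, affine maps $A_x^k$, and contact maps $\Phi_x^k$ on $B(0,15)$, such that
\begin{equation}\label{e:induct}
\|\Phi_x^k-\id\|_{C^2}\leq\sigma,\qquad |(A_x^k)^{-1}F_k-\Phi_x^k\circ\varphi_x^k|\leq\sigma'\quad\text{on }B(x,10\lambda^k).
\end{equation}
Here $\sigma'$ is a large multiple of $\kappa$ plus the error in Lemma \ref{l:transition} with $R=200/\lambda$, and $\sigma$ is a large multiple of $\sigma'$, depending on $\lambda$. Both are $o(1)$. To start, let $F_0=\varphi_{x_0}^0$ and $\Phi_x^0=\id$, and let $A_x^0$ be a transition map from $\varphi_x^0$ to $\varphi_{x_0}^0$.

Assume \eqref{e:induct} for $k$, and put $r=\lambda^{k+1}$. Let $\tau$ be a transition map from $\varphi_x^{k+1}$ to $\varphi_x^k$ which fixes $0$, let $A'$ be the tangent map of $\Phi_x^k$ at $0$, and set
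\begin{equation}\label{e:frames}
A_x^{k+1}:=A_x^kA'\tau.
\end{equation}
The contact map $(A'\tau)^{-1}\Phi_x^k\tau$ fixes $0$. Since $\tau$ contracts by $\lambda$, the horizontal differential of this map is $I+O(\lambda\sigma)$ on a large ball. By (H3) and \eqref{e:induct},
\[
|(A_x^{k+1})^{-1}F_k-\varphi_x^{k+1}|\leq C\lambda\sigma+C(\lambda)\sigma'\quad\text{on }B(x,20r).
\]
Fix a maximal $s_0r$-separated set $\{y_i\}\subset X$, independent of $x$. For $y_i\in B(x,\frac{39}{2}r)$, put $a_i=\varphi_x^{k+1}(y_i)$ and $b_i=F_k(y_i)$. By Lemma \ref{l:interp}(i)--(ii), the map $\Phi_x^{k+1}:=(A_x^{k+1})^{-1}\calT_{a,b}$ is contact, and
\[
\|\Phi_x^{k+1}-\id\|_{C^2}\leq C\lambda\sigma+C(\lambda)\sigma'\leq\sigma,
\]
if we first choose $\lambda$ small and then $\sigma/\sigma'$ large.

For $y\in B(x,10r)$, the point $\calT_{a,b}(\varphi_x^{k+1}(y))$ is a candidate for $F_{k+1}(y)$. Define $F_{k+1}(y)$ by choosing any one such $x\in E$. For two choices of $x$, the values $b_i$ are the same. By Lemma \ref{l:transition}, the images of $y$, and of the points $y_i\in B(y,4r)$, differ by one isometry and a small error. By Lemma \ref{l:interp}(i) and (iii), the two candidates, read through either of the maps $(A_x^{k+1})^{-1}$, differ by a constant times this error. The constant does not depend on $\sigma$ or $\sigma'$. This gives \eqref{e:induct} for $k+1$.

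Put $A_{x,\lambda^k}=A_x^k$. For $\lambda^{k+1}<r<\lambda^k$, let $A_{x,r}$ be $A_x^k$ composed with a transition map from $\varphi_{x,r}$ to $\varphi_x^k$. For $x=x'$ and consecutive scales, (b) follows from \eqref{e:frames}. If $r=r'=\lambda^k$ and $d_X(x,x')\leq r$, then \eqref{e:induct} shows that $A_{x,r}^{-1}A_{x',r}-\tau=o(1)$ on an $o(1)$-dense subset of $B(0,1)$. This difference is affine in the Euclidean sense, so (b) holds again. For $r=r'=1$, (b) holds by the definition of $A_x^0$. The general case follows by composing a bounded number of these cases.

The map $A'\tau$ in \eqref{e:frames} is $2\lambda$-Lipschitz, and moves $0$ by $o(1)$. Hence $F(y):=\lim_kA_y^k(0)$ exists for $y\in E$, and $A_{y,r}^{-1}F(y)=o(1)$ for all $r$. Now (a) follows from (b) with $x'=y$ and $r'=r$. Continuity follows from (a), since the Lipschitz constant of $A_x^k$ is at most $(2\lambda)^k$.
\end{proof}

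\begin{proof}[Proof of Theorem \ref{reifenberg}]
Apply Proposition \ref{p:coord} with $E=B(x_0,2)$. By (b) and induction, $A_{x,2^{-k}}$ multiplies distances by a factor between $C^{-1}(2+o(1))^{-k}$ and $C(2-o(1))^{-k}$. Using (a) with $r=2^{-k}\sim d_X(x,y)$ gives the H\"older bounds.

Let $p\in B(0,1)$. Assume that $x_k\in E$ and $p_k:=A_{x_k,2^{-k}}^{-1}(p)\in B(0,1)$, which holds for $k=0$. Choose $x_{k+1}$ such that $\varphi_{x_k,2^{-k}}(x_{k+1})$ is within $\kappa$ of $p_k$. Then $p_{k+1}=o(1)$ by (b), with a bound independent of $k$. So $d_X(x_0,x_1)\leq1+o(1)$, and $d_X(x_k,x_{k+1})=o(1)2^{-k}$ for $k\geq1$. The points $x_k$ therefore stay in $E$ and converge. By (a), $F(x_k)\to p$.
\end{proof}

\section{Differentiability spaces with Heisenberg tangents}\label{s:diff}

\subsection{Definitions and preliminaries}\label{s:prelim}
Let $(U,\pi)$ be a chart of dimension $k$ in a differentiability space. The uniqueness of $Df(x)$ means that $\xi\mapsto\Lip(\xi\cdot\pi)(x)$ is a norm on $\R^k$. So, after decomposing $U$, we may assume that $\mu(U)<\infty$ and
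\begin{equation}\label{e:DLip}
|Df(x)|\leq C_0\Lip f(x)\quad\text{for almost every }x\in U.
\end{equation}
We use two known results.
\begin{itemize}
\item[(D1)] If $f_i$ are uniformly Lipschitz and $f_i\to0$ uniformly, then $\int_UDf_i\,d\mu\to0$.
\item[(D2)] For almost every $x\in U$, there is a norm $\|\cdot\|_x$ on $\R^k$ with the following property. Whenever $(X,d_X/r_i,x,(\pi-\pi(x))/r_i)$ converges to $(Y,d_Y,y,P)$ for some $r_i\to0$, the map $P\colon Y\to(\R^k,\|\cdot\|_x)$ is a \emph{submetry}: it maps each ball onto a ball of the same radius, centred at the image of the centre.
\end{itemize}
Statement (D1) holds because the components of $D$ are Weaver derivations, see Schioppa \cite{Sch}; this rests on the $k$ independent Alberti representations found by Bate \cite{Bate15}. Statement (D2) is due to Cheeger, Kleiner, and Schioppa \cite{CKS}.

For a homogeneous distance $d$, write $\|z\|_d:=d(0,(z,0))$. The next lemma is proved in Appendix \ref{a:linear}.

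\begin{lemma}\label{l:linear}
Let $P\colon(\He^n,d)\to(\R^k,\|\cdot\|)$ be a submetry with $P(0)=0$. Then the unit ball of $\|\cdot\|$ is a linear image of $\{\|z\|_d\leq1\}$, so $k\leq2n$. If $k=2n$, then $P(z,t)=Oz$, where $O$ is a linear isometry from $\|\cdot\|_d$ to $\|\cdot\|$.
\end{lemma}

From (D1) we get an approximate integration by parts formula.

\begin{lemma}\label{l:ibp}
For almost every $x\in U$,
\[
\lim_{r\to0}\ \sup_f\frac1{\mu(B(x,r))}\left|\int_UDf\,d\mu\right|=0,
\]
where the supremum is over $1$-Lipschitz functions with $|f|\leq r$ supported in $B(x,r)$.
\end{lemma}
\begin{proof}
Otherwise there are $c>0$, an index $j$, and a set $S$ of positive outer measure, such that each point of $S$ is the centre of arbitrarily small balls $B$ carrying an admissible function $f_B$ with $\int_UD_jf_B\,d\mu\geq c\mu(B)$. By Vitali's theorem, we may choose finitely many disjoint such balls, of radius at most $1/i$, whose total measure is bounded below independently of $i$. The sum of the functions $f_B$ is $2$-Lipschitz and bounded by $1/i$. This contradicts (D1).
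\end{proof}

\subsection{Reduction to unit scale}
Theorem \ref{main} will follow from the next proposition.

\begin{proposition}\label{p:unit}
Fix a homogeneous distance $d$, a compact group $\calO\subset GL(2n)$, and $C_0\geq1$. There is $\kappa>0$ with the following property. Let $\mu$ be $C_0$-doubling for radii up to $1/\kappa$. Let $(E,\pi)$ be a chart of dimension $2n$ satisfying \eqref{e:DLip}, where $E\subset B(x_0,200)$ is compact, $x_0\in E$, $\pi(x_0)=0$, and $\pi$ is $C_0$-Lipschitz. Assume the following.
\begin{itemize}
\item[(A1)] For $x\in E$ and $0<r\leq1$, there are a $\kappa$-approximation $\varphi=\varphi_{x,r}$, a matrix $O=O_{x,r}\in\calO$, and a number $0<m=m_{x,r}\leq1+\kappa$, such that
\begin{align}
|\pi(y)-\pi(x)-rOz(\varphi(y))|&\leq\kappa r,\qquad y\in B(x,r/\kappa),\label{e:C2}\\
\left|\int g\circ\varphi\,d\mu-mr^Q\int g\right|&\leq\kappa mr^Q\label{e:C3}
\end{align}
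for all $1$-Lipschitz $g\colon\He^n\to[-1,1]$ supported in $B(0,1/(2\kappa))$. Moreover, $O_{x_0,1}=I$ and $m_{x_0,1}\geq1-\kappa$.
\item[(A2)] $\mu(B(x_0,200)\setminus E)\leq\kappa$.
\item[(A3)] $|\int_EDf\,d\mu|\leq\kappa$ for all $1$-Lipschitz $f$ supported in $B(x_0,200)$ with $|f|\leq200$.
\end{itemize}
Then $E$ contains a compact set of positive measure which is bilipschitz equivalent to a subset of $\He^n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
First let $K\subset X$ be compact, and let $F\colon K\to\He^n$ be bilipschitz. Let $\pi$ be a Lipschitz extension of $z\circ F$. By (D), $\mu|_K\ll\calH^Q$. Pansu's theorem \cite{Pansu} therefore shows that every Lipschitz function has a unique derivative with respect to $\pi$, along $K$, at almost every point of $K$. Since $\mu$ is doubling, $\dist(y,K)=o(d_X(x,y))$ at density points $x$ of $K$, so these are also derivatives along $X$. Hence $(K,\pi)$ is a chart of dimension $2n$.

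For the converse, let $(U,\pi)$ be a compact chart of dimension $2n$ and positive measure, satisfying \eqref{e:DLip}. By exhaustion, it suffices to find one compact subset of $U$ of positive measure which embeds in $\He^n$. Combine (T), (D2), and Lemma \ref{l:linear} with a compactness argument. For almost every $x\in U$, every $\kappa>0$, and all small $r$, we get a $\kappa$-approximation at $(x,r)$, with target $(\He^n,d_x)$, which satisfies \eqref{e:C2}--\eqref{e:C3}. Here $O$ is an isometry from $\|\cdot\|_{d_x}$ to $\|\cdot\|_x$, and $m$ is the ratio of $\mu(B(x,r))$ to the volume of a $d_x$-ball of radius $r$.

The pairs $(d_x,\|\cdot\|_x)$ lie in a separable metric space, if we compare distances, and norms, by the logarithm of the bilipschitz constant of the identity. So, there is one such pair $(d,\|\cdot\|)$, each neighbourhood of which is attained on a set of positive outer measure. After a linear change of $\pi$, we have $\|\cdot\|=\|\cdot\|_d$. Let $\calO$ be the group of linear isometries of this norm. Choose $C_0$ which also works for the maps $O^{-1}\pi$, $O\in\calO$, and take $\kappa$ from Proposition \ref{p:unit}.

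Let $\kappa'\ll\kappa$. Using (D) and a countable decomposition, we find a set $S\subset U$ of positive outer measure and $m_0,r_0>0$ with these properties. For $x\in S$ and $r\leq r_0$, there are $\kappa'$-approximations as above, now with target $(\He^n,d)$, $O\in\calO$, and $m\leq(1+\kappa')m_0$. Also, $m\geq m_0$ for arbitrarily small $r$. The first property passes to $\bar S$, with $\kappa$ in place of $\kappa'$, by recentring the approximations.

Choose $x_0\in S$ which is a density point of $\bar S$, and at which Lemma \ref{l:ibp} holds. Choose a small $r$ for which $m\geq m_0$ at $(x_0,r)$. Divide $d_X$ and $\pi-\pi(x_0)$ by $r$, divide $\mu$ by $m_0r^Q$, and compose $\pi$ with $O_{x_0,r}^{-1}$. Then $E=\bar S\cap B(x_0,200)$ satisfies (A1)--(A3).
\end{proof}

\section{The choice of gauge}\label{s:gauge}

In this section and the next, we prove Proposition \ref{p:unit}. Implicit constants may depend on $d$, $\calO$, and $C_0$. Choose $\Lambda\geq1$ such that an affine map $A$ multiplies distances by a factor in $[r/\Lambda,\Lambda r]$ whenever $|rOL(A)^{-1}-I|\leq\frac12$ for some $O\in\calO$. Put $R=200\Lambda$ and $R'=2\Lambda R$.

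We then choose three parameters, in the order
\[
1\gg\eta\gg\eps\gg\kappa.
\]
In particular, $\eps\leq\eta^2$. Let $F$ and $A_{x,r}$ be given by Proposition \ref{p:coord}. We take $\kappa\leq\eps^4$ so small that the errors in that proposition, for radii up to $10R+200$ and measured with $d$, are at most $\eps^4$. By (A2) and doubling, we may also assume that $E$ is $\eps^4$-dense in $B(x_0,199)$.

From now on, $r_k:=2^{-k}$, and $N>20$ is an arbitrary integer. The symbol $o(1)$ denotes a quantity which tends to zero as $\eps\to0$ with $\eta$ fixed. \emph{No estimate will depend on $N$}.

\subsection{A family of contact maps}
Let $\calK$ be the set of continuous maps $w\colon\He^n\to\R^{2n}$, supported in $B(0,3)$, which on every ball $B(p,r)$ are within $\eps r$ of a linear function. These maps are uniformly H\"older, and $|w|\lesssim\eps$. So $\calK$ is convex, and compact in the uniform norm. For $w\in\calK$ and $0\leq j\leq N$, define
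\begin{equation}\label{e:hj}
h_j:=\int_{r_{j+1}^2}^{r_j^2}s\Delta e^{s\Delta}\curl w\,ds,\qquad v_j:=-J\nabla h_j,\qquad v:=\sum_{j=0}^Nv_j.
\end{equation}
The heat kernel is a Schwartz function \cite{FS}. Hence $h_j$ is obtained from $w$ by convolution with a Schwartz kernel at scale $r_j$, and this operation annihilates linear functions. The linear approximations of $w$ on $B(p,r)$ and $B(p,2r)$ differ by $O(\eps r)$ on these balls. It follows that
\begin{equation}\label{e:hbounds}
|\nabla^ih_j|\lesssim_i\eps r_j^{2-i},\qquad i\geq0.
\end{equation}
The vector field $h_jT+\sum_i(v_j)_iZ_i$ generates a flow of contact maps \cite{KR}. Let $\Phi_j$ be its time-one map, and put
\[
\Psi:=\Phi_N\circ\cdots\circ\Phi_0.
\]

\begin{lemma}\label{l:flow}
Let $p\in\He^n$ and $r=r_k$ with $0\leq k\leq N$. There are an affine map $\calA=\calA_{p,r}$ and a linear function $\ell$ such that $\Xi=\Xi_{p,r}:=\calA^{-1}\Psi^{-1}$ satisfies, for $q,q'\in B(p,R'r)$,
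\begin{gather}
d(\Xi^{\pm1}q,q)\lesssim\sqrt\eps\,r,\qquad d(\Xi^{\pm1}q,\Xi^{\pm1}q')\lesssim r^{1/4}d(q,q')^{3/4},\label{e:Xi1}\\
z(\Xi q)=z(q)+O(\eps r),\qquad z(\Xi q)=z(q)-v(q)+\ell(q)+O(\eps^{3/2}r).\label{e:Xi2}
\end{gather}
For $k=0$, we may take $\calA=\id$ and $\ell=0$.
\end{lemma}

\begin{proof}
By \eqref{e:hbounds}, and after scaling to $r_j=1$, the flow is generated by a vector field of size $O(\eps)$ with all its derivatives. Therefore $d(\Phi_j^{\pm1}q,q)\lesssim\sqrt\eps\,r_j$, and
\[
|\nabla^i(z\circ\Phi_j^{-1}-z+v_j)|\lesssim\eps^2r_j^{1-i},\qquad i=0,1,2.
\]
In particular, $L(\Phi_j^{\pm1})=I+O(\eps)$. Write $\Psi^{-1}=\Theta_k\circ\Upsilon$, where $\Theta_k=\Phi_0^{-1}\cdots\Phi_{k-1}^{-1}$ and $\Upsilon=\Phi_k^{-1}\cdots\Phi_N^{-1}$.

We first treat $\Upsilon$. Summing geometric series, and using $|\nabla v_j|\lesssim\eps$ to change the points at which the $v_j$ are evaluated, we get
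\[
d(\Upsilon^{\pm1}q,q)\lesssim\sqrt\eps\,r,\qquad z\circ\Upsilon=z-\sum_{j\geq k}v_j+O(\eps^{3/2}r).
\]
If $d(q,q')\sim2^{-i}r$, then the maps with $k\leq j<k+i$ expand sub-Riemannian distances by at most $(1+C\eps)^i$, and the later ones move points by $O(2^{-i}r)$ in total. This gives the H\"older bound for $\Upsilon^{\pm1}$.

For a contact map $\Theta$, let $\Gamma(\Theta):=L(\Theta)^{-1}\nabla L(\Theta)$, a field of bilinear maps. It is unchanged when $\Theta$ is composed on the left with an affine map. With $L=L(\Theta')$, the chain rule reads
\[
\Gamma(\Theta\circ\Theta')=\Gamma(\Theta')+L^{-1}\big(\Gamma(\Theta)\circ\Theta'\big)[L\,\cdot,L\,\cdot].
\]
Put $v_{<k}=\sum_{j<k}v_j$, so that $|\nabla^2v_{<k}|\lesssim\eps/r_k$ and $|\nabla^3v_{<k}|\lesssim\eps/r_k^2$. Applying the chain rule to $\Theta_{k+1}=\Theta_k\circ\Phi_k^{-1}$, we see that $\gamma_k:=\sup|\Gamma(\Theta_k)+\nabla^2v_{<k}|$ satisfies
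\[
\gamma_0=0,\qquad \gamma_{k+1}\leq(1+C\eps)\gamma_k+C\eps^{3/2}/r_k.
\]
Hence $\gamma_k\lesssim\eps^{3/2}/r_k$, and $|\Gamma(\Theta_k)|\lesssim\eps/r_k$.

Let $\calA$ be the tangent map of $\Theta_k$ at $p$, and $\Theta=\calA^{-1}\Theta_k$. Integrating $\nabla L(\Theta)=L(\Theta)\Gamma(\Theta_k)$ from $p$ gives $L(\Theta)=I+O(\eps)$ on $B(p,CR'r)$. Thus $z\circ\Theta-z$ is $O(\eps)$-Lipschitz near $p$, and $|\nabla^2(z\circ\Theta+v_{<k})|\lesssim\eps^{3/2}/r$. Since $\Xi=\Theta\circ\Upsilon$, the lemma follows from (H2), a rescaled (H3), and the estimates for $\Upsilon$.
\end{proof}

\subsection{The stopping function}
Fix $w\in\calK$, and let $G:=\Psi\circ F\colon E\to\He^n$. Extend $G$ to $X_0:=B(x_0,150)$ by assigning to each point the value at a nearest point of $E$, chosen in a Borel way independent of $w$. Put $\nu:=G_\sharp(\mu|_{X_0})$.

To express $\pi$ in the coordinates $G$, fix a dense sequence $(x_i)$ in $E$. Let $\Pi(p)$ be the mean of the values $\pi(x_i)$ with the weights
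\[
2^{-i}\big(\dist(p,G(E))+\eps^2r_N-d(p,G(x_i))\big)_+,
\]
and put $u:=\Pi-z$. Proposition \ref{p:coord}(a) and the case $k=0$ of Lemma \ref{l:flow} show that $d(G,\varphi_{x_0,1})\lesssim\sqrt\eps$ on $X_0$, and
\begin{equation}\label{e:top}
\dist(\cdot,G(E))\lesssim\eps^3,\qquad u+v=O(\eps^{3/2}),\qquad u=O(\eps)\qquad\text{on }B(0,120).
\end{equation}
Indeed, $F(E)$ is $O(\eps^4)$-dense in $B(0,190)$. If $x_i$ contributes to $\Pi(p)$, then $F(x_i)$ is within $O(\eps^{3/2})$ of $\Psi^{-1}(p)$, and $\pi(x_i)=z(F(x_i))+O(\eps^4)$.

Let $\chi\geq0$ be smooth, even, and supported in $B(0,1)$, with integral $1$. Put $\chi_k=r_k^{-Q}\chi\circ\delta_{1/r_k}$ and $g*\chi_k(p)=\int g(q)\chi_k(q^{-1}p)\,dq$. This convolution fixes linear functions. For $q\in B(0,100)$ and $0\leq k\leq N$, define
\[
b_k(q):=\max\left\{\frac{|\nabla(u*\chi_k)(q)|}{\eta},\ \frac{|\nu*\chi_k(q)-1|}{\eta},\ \frac{\dist(q,G(E))}{\eps^2r_k}\right\}.
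\]
Write $[s]$ for the point of $[0,1]$ nearest to $s$. The \emph{stopping function} is
\begin{equation}\label{e:rho}
\rho(p):=\max\left\{r_N,\ 2^{-10}[d(p,0)-1],\ \max_{q,k}\Big(r_k[b_k(q)-1]-\frac{d(p,q)}{100}\Big)\right\}.
\end{equation}
It is $\frac1{100}$-Lipschitz. By \eqref{e:top} and \eqref{e:C3}, $b_k\leq1$ for $k\leq10$, so $\rho\leq2^{-10}$. Directly from the definition,
\begin{equation}\label{e:active}
p\in B(0,4),\quad r_k\geq2\rho(p)\qquad\Longrightarrow\qquad b_k<2\ \text{ on }B(p,49r_k).
\end{equation}

Above the stopping scale, $G$ is nearly affine, with controlled distortion:

\begin{lemma}\label{l:local}
Let $p\in B(0,4)$ and $r=r_k\in[2\rho(p),1]$, and choose $x\in E$ with $d(G(x),p)<2\eps^2r$. Write $\varphi,O,m$ for the objects in \textup{(A1)} at $(x,r)$, and put
\[
\Xi=\Xi_{p,r},\qquad A=\calA_{p,r}^{-1}A_{x,r},\qquad M_0=rOL(A)^{-1},\qquad a_0=mr^Q/\operatorname{Jac}A.
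\]
\begin{itemize}
\item[(L1)] $|M_0-I|+|a_0-1|\lesssim\eta$. If $r\geq 2^{-20}$, this quantity is $o(1)$.
\item[(L2)] $d(\Xi G(y),A\varphi(y))\lesssim\eps^4r$ for $y\in E\cap B(x,Rr)$.
\item[(L3)] Assume that $y\in X_0$ and $G(y)\in B(p,40r)$, or that $A\varphi(y)\in B(p,40r)$. Then $y\in X_0\cap B(x,Rr)$, and the quantities
\[
\dist(y,E),\qquad d(G(y),A\varphi(y)),\qquad |\pi(y)-\pi(x)-M_0(z(G(y))-z(p))|
\]
are all $O(\sqrt\eps\,r)$.
\item[(L4)] On $B(p,40r)$, the function $u$ is within $O(\eps r)$ of a linear function with gradient $M_0-I$, and $u+v$ is within $O(\eta\eps r)$ of a linear function.
\item[(L5)] If $g$ is supported in $B(p,40r)$, $|g|\lesssim1$, and $|\nabla g|\lesssim1/r$, then $\int g\,d\nu=a_0\int g+o(1)r^Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The point $x$ exists by \eqref{e:active}. We fix $p$ and use induction on $k$, marking the objects at scale $2r$ with a plus sign. For $k=0$, their role is played by $\varphi^+=\varphi_{x_0,1}$, $A^+=\id$, $M_0^+=I$, and $a_0^+=1$, with $r$ in place of $2r$.

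By (L3) at scale $2r$, we have $x\in B(x^+,2Rr)$. Let $\tau$ be a transition map from $\varphi$ to $\varphi^+$. Comparing \eqref{e:C2} at the two scales gives $2O^+L(\tau)=O+o(1)$. By \eqref{e:Xi1}, $L(\calA_{p,r}^{-1}\calA_{p,2r})=I+o(1)$. Finally,
\[
A=(\calA_{p,r}^{-1}\calA_{p,2r})\,A^+\,(A_{x^+,2r}^{-1}A_{x,r}),
\]
and the last factor is $\tau+o(1)$ by Proposition \ref{p:coord}(b). Therefore $M_0=M_0^++o(1)$. In particular, $A$ multiplies distances by a factor in $[r/\Lambda,\Lambda r]$, and $a_0\lesssim 1$.

Since $\Xi G=\calA_{p,r}^{-1}F$, Proposition \ref{p:coord}(a) gives (L2). The points in (L2) lie in $B(p,R'r)$, so \eqref{e:Xi1} gives
\begin{equation}\label{e:GA}
d(G(y),A\varphi(y))\lesssim\sqrt\eps\,r,\qquad y\in E\cap B(x,Rr).
\end{equation}
Also, by \eqref{e:C2} and (L2),
\begin{equation}\label{e:piXi}
\pi(y)=\pi(x)+M_0\big(z(\Xi G(y))-z(A(0))\big)+O(\eps^4r),\qquad y\in E\cap B(x,Rr).
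\end{equation}

We turn to (L3). Let $y\in X_0$ with $G(y)\in B(p,50r)$. By (L3) at scale $2r$, applied to both $y$ and $x$, we have $y\in B(x,Rr/2)$ and $\dist(y,E)\lesssim\sqrt\eps\,r$. The other two bounds follow from \eqref{e:GA}--\eqref{e:piXi} at the nearest point of $E$. Assume instead that $A\varphi(y)\in B(p,40r)$. By \eqref{e:active}, there is $y'\in E$ with $d(G(y'),A\varphi(y))<2\eps^2r$. The first case applies to $y'$, so $d_X(y,y')\lesssim\sqrt\eps\,r$ by \eqref{e:GA}. Thus $y\in X_0$, and we conclude as before.

Let $q\in B(p,40r)$. By \eqref{e:active}, each $x_i$ which contributes to $\Pi(q)$ has $d(G(x_i),q)\leq3\eps^2r$. It then lies in $B(x,Rr)$, and $d(\Xi G(x_i),\Xi q)\lesssim\eps^{3/2}r$ by \eqref{e:Xi1}. So \eqref{e:piXi} shows that
\begin{equation}\label{e:Pi}
\Pi=\text{constant}+M_0\,z\circ\Xi+O(\eps^{3/2}r)\quad\text{on }B(p,40r).
\end{equation}
With \eqref{e:Xi2}, this gives the first half of (L4). Next, (L3) and \eqref{e:C3} give
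\[
\int g\,d\nu=\int g(A\varphi(y))\,d\mu(y)+o(1)r^Q=mr^Q\int g\circ A+o(1)r^Q,
\]
which is (L5).

We now know that $\nabla(u*\chi_k)(p)=M_0-I+O(\eps)$ and $\nu*\chi_k(p)=a_0+o(1)$. Since $b_k(p)<2$, both $|M_0-I|$ and $|a_0-1|$ are at most $3\eta$. Comparing (L5) at the two scales gives $a_0=a_0^++o(1)$, and the second claim of (L1) follows. Finally, write $M_0\,z\circ\Xi=z\circ\Xi+(M_0-I)z\circ\Xi$ in \eqref{e:Pi}. Use the second formula of \eqref{e:Xi2} for the first term, and the first formula for the second term. This gives the second half of (L4). No constant above was inherited from the previous scale, so the induction closes.
\end{proof}

Let $y,y'\in X_0$ and $G(y)\in B(0,4)$. Apply (L3) with $p=G(y)$, at the smallest admissible scale at which it covers $y'$. If there is no such scale, use $d(G,\varphi_{x_0,1})\lesssim\sqrt\eps$ instead. We obtain
\begin{equation}\label{e:coarse}
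d(G(y),G(y'))+\sqrt\eps\,\rho(G(y))\sim d_X(y,y')+\sqrt\eps\,\rho(G(y)).
\end{equation}

\subsection{The fixed point}
We next smooth $u$ at the stopping scale. Take a fixed bump function of $\rho/r_k$, convolve it with $\chi_k$, and normalise the sum over $k$. This gives a smooth partition of unity $\{\beta_k\}$, depending continuously on $\rho$, such that $|\nabla^i\beta_k|\lesssim_ir_k^{-i}$, and $\beta_k(p)\neq0$ only if $4\rho(p)\leq r_k\leq64\rho(p)$. Define
\[
\calS g:=\sum_k\beta_k\,(g*\chi_k).
\]
This operator is positive and fixes linear functions. If $g$ is within $\sigma\rho(p)$ of a linear function $\ell$ on $B(p,80\rho(p))$, then
\begin{equation}\label{e:S}
|\nabla^i(\calS g-\ell)(p)|\lesssim\sigma\rho(p)^{1-i},\qquad i=0,1,2.
\end{equation}
Fix a smooth cutoff $0\leq\zeta\leq1$ which equals $1$ on $B(0,2)$ and is supported in $B(0,3)$.

\begin{proposition}\label{p:gauge}
There is $w\in\calK$ such that $\tilde u:=\zeta\calS u$ satisfies $|\curl\tilde u|\lesssim\eps$.
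\end{proposition}

\begin{proof}
For $w\in\calK$, put $W=\calS(u+v)$ on $B(0,4)$. By (L4) and \eqref{e:S},
\begin{equation}\label{e:W}
|\nabla^2W|\lesssim\eta\eps/\rho.
\end{equation}
We claim that $W$ is within $O(\eta\eps s)$ of a linear function on each ball $B(p,s)$ with $p\in B(0,\frac72)$ and $s\leq\frac14$. For $s\ll\rho(p)$, this follows from \eqref{e:W} and (H2). For the remaining $s$, use (L4) with $r\sim\max\{s,\rho(p)\}$ and the positivity of $\calS$. Also, $|W|\lesssim\eps^{3/2}\leq\eta\eps$ by \eqref{e:top}. The approximating linear functions thus have gradient $O(\eta\eps\log(1/s))$. Consequently, $\zeta W$ is within $O(\eta\eps s)$ of a linear function on every ball of radius $s$. If $\eta$ is small, $\zeta W\in\calK$.

Each of $v$, $\Psi$, $u$, $b_k$, $\rho$, and $\beta_k$ depends continuously on $w$, locally uniformly on $\He^n$. By Schauder's theorem, there is $w\in\calK$ with
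\[
w=\zeta\calS(u+v).
\]
By \eqref{e:W}, this $w$ is smooth, with $|\nabla^2w|\lesssim\eps/\rho\leq\eps/r_N$.

Since $\curl v_j=\Delta h_j$, integrating in \eqref{e:hj} gives, with $s=r_{N+1}^2$,
\[
\curl v=(1-s\Delta)e^{s\Delta}\curl w-(1-\Delta)e^\Delta\curl w=\curl w+O(\eps).
\]
Here we used that $\curl w$ is $O(\eps/r_N)$-Lipschitz, and $|w|\lesssim\eps$. On $B(0,2)$ we have $\tilde u=w-\calS v$, so $\curl\tilde u=\curl(v-\calS v)+O(\eps)$ there. Outside $B(0,2)$ we have $\rho\sim1$, so $|\nabla\tilde u|\lesssim\eps$ by \eqref{e:top}.

It remains to show that $|\nabla(v-\calS v)(p)|\lesssim\eps$. Let $r=\rho(p)$. The sum $v'$ of the $v_j$ with $r_j\geq r$ has $|\nabla^2v'|\lesssim\eps/r$, so the claim holds for $v'$ by (H2) and \eqref{e:S}. The remainder $v''$ has $|v''|\lesssim\eps r$, so $|\nabla\calS v''(p)|\lesssim\eps$. Let $\ell$ be the linear Taylor polynomial of $w$ at $p$. Then
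\[
|w(q)-\ell(q)|\lesssim\eps\,d(p,q)^2/r,\qquad q\in\He^n.
\]
This follows from (H2) for $d(p,q)\lesssim r$, and from $w\in\calK$ for larger distances. Inserting $w-\ell$ in \eqref{e:hj} gives $|\nabla v_j(p)|\lesssim\eps r_j/r$. Summing over $r_j<r$, we get $|\nabla v''(p)|\lesssim\eps$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Fix $w$ as in Proposition \ref{p:gauge}, and define
\[
M:=I+\nabla\tilde u,\qquad a:=1+\zeta(\calS\nu-1),\qquad \vartheta:=\frac{a}{\det M},\qquad \Omega:=\vartheta\,(M^{-1})^*\omega.
\]
These are smooth, and $M=I$, $a=1$ outside $B(0,3)$. At the stopping scale, $M$ is the derivative of $\pi$ and $a$ is the density of $\mu$. One may think of $\vartheta$ as the density of $\mu$ along the fibres of $\pi$, and of $\Omega$ as the curvature of this fibration. Fix a Euclidean norm $|\cdot|_*$ on $2$-forms which is invariant under the compact group $\calO$.

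\begin{lemma}\label{l:pointwise}
The following statements hold.
\begin{itemize}
\item[(i)] $|M-I|+|a-1|$ is $O(\eta)$ everywhere, and $o(1)$ outside $B(0,\frac32)$. Moreover, $|\nabla M|+|\nabla a|=o(1)/\rho$.
\item[(ii)] $|\Omega|_*\leq|\omega|_*+o(1)$.
\item[(iii)] Let $B\subset B(0,2)$ be a ball of radius $\gtrsim\sup_B\rho$. If $g$ is supported in $B$, $|g|\lesssim1$, and $|\nabla g|\lesssim1/\rho$, then $\int g\,d\nu=\int ga+o(1)|B|$.
\item[(iv)] $\int(a-1)=o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:local} at $p\in B(0,3)$ with $2\rho(p)\leq r<4\rho(p)$. By (L4), (L5), and \eqref{e:S}, we have $I+\nabla\calS u(p)=M_0+o(1)$ and $\calS\nu(p)=a_0+o(1)$, and the gradients of these quantities are $o(1)/\rho(p)$. Now (i) follows from (L1) and \eqref{e:top}, because $\rho\geq2^{-11}$ outside $B(0,\frac32)$.

It suffices to prove (ii) on $B(0,2)$. If $L(A)^*\omega=c\omega$, then
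\[
a_0=mr^Q|c|^{-n-1},\qquad \det M_0=r^{2n}|c|^{-n},\qquad (M_0^{-1})^*\omega=cr^{-2}(O^{-1})^*\omega.
\]
Hence $\Omega(p)=\pm m(O^{-1})^*\omega+o(1)$, and $m\leq1+\kappa$.

For (iii), split $g$ by a partition of unity subordinate to boundedly overlapping balls $B(p_i,\rho(p_i))$, and apply (L5) to each piece. For (iv), fix a smooth $\zeta_1$ which equals $1$ on $B(0,\frac32)$ and is supported in $B(0,\frac74)$. By (i), (iii), and \eqref{e:C3} at $(x_0,1)$,
\[
\int(a-1)=\int\zeta_1\,d\nu-\int\zeta_1+o(1)=o(1).\qedhere
\]
\end{proof}

\subsection{Integration by parts}
We now transfer (A3) to $\He^n$. This is the only place where (A3) is used. Gradients of real functions are treated as row vectors.

\begin{lemma}\label{l:div}
For every $g\in C_c^\infty(\He^n)$,
\[
\left|\int\nabla g\,(aM^{-1}-I)\right|\leq o(1)\|\nabla g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
It suffices to show that the integral is $o(1)$ for all $1$-Lipschitz $g$. Indeed, let $\|\nabla g\|_{L^2}=1$ and $\lambda>1$. On the set where the maximal function of $|\nabla g|$ is at most $\lambda$, the function $g$ is $C\lambda$-Lipschitz, by the Poincar\'e inequality \cite{HK}. The complement has measure $O(\lambda^{-2})$. So, a Lipschitz extension $g'$ satisfies $\|\nabla(g-g')\|_{L^1}\lesssim1/\lambda$, and the integral is $o(1)\lambda+O(1/\lambda)$. Then let $\lambda\to\infty$ slowly.

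Let $g$ be $1$-Lipschitz with $g(0)=0$. By Lemma \ref{l:pointwise}(i), we may replace $g$ by $\zeta_1g$. Then $\int\nabla g=0$, and we need to bound $\int a\nabla g\,M^{-1}$. The function $\tilde g=\calS g$ is supported in $B(0,2)$, and
\[
|g-\tilde g|\lesssim\rho,\qquad |\nabla\tilde g|\lesssim1,\qquad |\nabla^2\tilde g|\lesssim1/\rho.
\]
Integrating by parts, and using $|\nabla(aM^{-1})|=o(1)/\rho$, we may replace $g$ by $\tilde g$. Put $\alpha=\nabla\tilde g\,M^{-1}$, so that $|\alpha|\lesssim1$ and $|\nabla\alpha|\lesssim1/\rho$. By Lemma \ref{l:pointwise}(iii), it remains to prove that
\begin{equation}\label{e:alpha}
\int_{X_0}\alpha\circ G\,d\mu=o(1).
\end{equation}

Put $s=\eps^{1/8}$ and $\sigma=\rho\circ G$. By \eqref{e:coarse}, $\sigma$ is nearly constant on each ball $B(y,Cs\sigma(y))$ with $G(y)\in B(0,3)$. Choose a maximal family of disjoint balls $B_i=B(y_i,s\sigma(y_i))$ with $p_i:=G(y_i)\in B(0,3)$. The balls $5B_i$ cover $G^{-1}(B(0,3))$, and by doubling the balls $10B_i$ have bounded overlap. Let $\xi_i$ be functions supported in $10B_i$, with Lipschitz constant $O(1/(s\sigma(y_i)))$, whose sum is $1$ on $G^{-1}(B(0,3))$. Define
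\[
\psi:=\sum_i\xi_i\ell_i,\qquad \ell_i(y):=\tilde g(p_i)+\alpha(p_i)(\pi(y)-\pi(y_i)).
\]
Only points $p_i\in B(0,2)$ contribute. By (L3) and (H2), on $10B_i$ we have
\[
|\ell_i-\tilde g\circ G|\lesssim(s^2+\sqrt\eps)\sigma\lesssim s^2\sigma,\qquad |\alpha\circ G-\alpha(p_i)|\lesssim s.
\]
Consequently, $|\psi-\tilde g\circ G|\lesssim s^2\sigma$ on $X_0$, and $\psi-\ell_i$ is $O(s)$-Lipschitz on $10B_i$. By \eqref{e:DLip},
\[
D\psi=\alpha\circ G+O(s)\quad\text{almost everywhere on }E\cap X_0.
\]
The function $\psi$ is bounded, supported in $B(x_0,3)$, and $O(1)$-Lipschitz on $X$. For pairs with $d_X(y,y')\leq s\sigma(y)$, the Lipschitz bound was just seen. For the other pairs, it follows from $|\psi-\tilde g\circ G|\lesssim s^2\sigma$ and \eqref{e:coarse}. Now (A2) and (A3) give \eqref{e:alpha}.
\end{proof}

\subsection{The energy estimate}
Write $f:=\vartheta-1$.

\begin{proposition}\label{p:energy}
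The quantity $\calE:=\|\nabla\tilde u\|_{L^2}+\|f\|_{L^2}$ is $o(1)$.
\end{proposition}

\begin{proof}
We have $|\nabla\tilde u|+|f|\lesssim\eta$, so $\calE\lesssim1$. Since $aM^{-1}=\vartheta\det M\cdot M^{-1}$,
\[
aM^{-1}-I=(f+\dv\tilde u)I-\nabla\tilde u+O\big(\eta(|f|+|\nabla\tilde u|)\big).
\]
Insert this in Lemma \ref{l:div}, and look at the $j$th column. Integrating by parts,
\[
\int\Big(\dv\tilde u\,Z_jg-\sum_iZ_j\tilde u_i\,Z_ig\Big)=\sum_i\int g\,[Z_i,Z_j]\tilde u_i=\int g\,T(J\tilde u)_j.
\]
We obtain, for $g\in C_c^\infty$ and $1\leq j\leq2n$,
\begin{equation}\label{e:weak}
\left|\int fZ_jg+\int g\,T(J\tilde u)_j\right|\lesssim(\eta\calE+o(1))\|\nabla g\|_{L^2}.
\end{equation}

\emph{Step 1: the density along the fibres.} Take $g=Z_jh$ with $h\in C_c^\infty$, and sum over $j$. The second integrals add up to $\int Th\,\curl\tilde u$. Recall that $\|\nabla^2h\|_{L^2}+\|Th\|_{L^2}\lesssim\|\Delta h\|_{L^2}$, and that $\Delta C_c^\infty$ is dense in $L^2$ \cite{Folland}. By Proposition \ref{p:gauge}, it follows that
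\begin{equation}\label{e:f}
\|f\|_{L^2}\lesssim\eta\calE+o(1).
\end{equation}

\emph{Step 2: minors.} By \eqref{e:weak} and \eqref{e:f}, $|\int g\,T\tilde u_l|\lesssim(\eta\calE+o(1))\|\nabla g\|_{L^2}$ for every $l$. Taking $g=\tilde u_k$, we see that every $2\times2$ minor of $\nabla\tilde u$ satisfies
\begin{equation}\label{e:minor}
\left|\int(Z_i\tilde u_k\,Z_j\tilde u_l-Z_j\tilde u_k\,Z_i\tilde u_l)\right|=\left|\int\tilde u_k\,[Z_i,Z_j]\tilde u_l\right|\lesssim\eta\calE^2+o(1).
\end{equation}
The entries of $\nabla\tilde u$ have integral zero, and the minors of order at least $3$ are $O(\eta|\nabla\tilde u|^2)$. Hence, if $P$ is a minor of any order,
\begin{equation}\label{e:null}
\left|\int(P(M)-P(I))\right|\lesssim\eta\calE^2+o(1).
\end{equation}

\emph{Step 3: the curvature.} By Jacobi's formula, the coefficients of $\det M\cdot(M^{-1})^*\omega$ are linear combinations of minors of $M$ of order $2n-2$. (For $n=1$ they are constant.) Also,
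\[
\frac{\det M}{\vartheta}=2\det M-a+O(f^2).
\]
Therefore
\[
(\Omega-\omega)\frac{\det M}{\vartheta}=\big(\det M\cdot(M^{-1})^*\omega-\omega\big)-2(\det M-1)\omega+(a-1)\omega+O(f^2).
\]
By \eqref{e:null}, \eqref{e:f}, and Lemma \ref{l:pointwise}(iv), the integral of the right hand side is $O(\eta\calE^2)+o(1)$. On the other hand, Lemma \ref{l:pointwise}(ii) gives
\[
|\Omega-\omega|_*^2\leq o(1)-2\langle\omega,\Omega-\omega\rangle_*.
\]
Multiply this by $\det M/\vartheta\sim1$, and integrate over $B(0,3)$. The result is
\begin{equation}\label{e:Omega}
\|\Omega-\omega\|_{L^2}^2\lesssim\eta\calE^2+o(1).
\end{equation}

\emph{Step 4: Korn's identity.} Let $B=J\nabla\tilde u$. As a bilinear form,
\[
(\Omega-\omega)(\xi,\xi')=f\omega(\xi,\xi')-(B-B^T)\xi\cdot\xi'+O\big(\eta(|f|+|\nabla\tilde u|)|\xi||\xi'|\big).
\]
So $\|B-B^T\|_{L^2}^2\lesssim\eta\calE^2+o(1)$, by \eqref{e:f} and \eqref{e:Omega}. For Hilbert--Schmidt norms,
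\[
|\nabla\tilde u|^2=|B|^2=\tfrac12|B-B^T|^2+(\tr B)^2+\big(\tr(B^2)-(\tr B)^2\big).
\]
Here $\tr B=\curl\tilde u=O(\eps)$, and the last bracket is a linear combination of $2\times2$ minors of $\nabla\tilde u$. By \eqref{e:minor} and \eqref{e:f}, we conclude that $\calE^2\lesssim\eta\calE^2+o(1)$. If $\eta$ is small enough, the first term can be absorbed.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{p:unit}]
We first show that $\rho=r_N$ on most of $B(0,\frac12)$. Let $p\in B(0,\frac12)$ with $\rho(p)>r_N$. Then the last maximum in \eqref{e:rho} equals $\rho(p)$, and it is attained at some $(q,k)$. For this pair,
\[
b_k(q)>1,\qquad k\geq11,\qquad d(p,q)\leq100r_k,\qquad \rho(q)\leq\rho(p)+\frac{d(p,q)}{100}\leq r_k.
\]
In particular, $\rho\leq2r_k$ on $B(q,r_k)$, and Lemma \ref{l:local} applies at $q$ with $r=2r_k$. There are two cases.

Assume first that one of the first two terms of $b_k(q)$ exceeds $1$. By (L4) and \eqref{e:S}, $|u-\tilde u|\lesssim\eps r_k$ on $B(q,r_k)$. By Lemma \ref{l:pointwise}(iii), $\nu*\chi_k(q)=a*\chi_k(q)+o(1)$. With the Poincar\'e inequality, this shows that the mean of $|\nabla\tilde u|+|a-1|$ over $B(q,Cr_k)$ is $\gtrsim\eta$. Thus the maximal function of $|\nabla\tilde u|+|f|$ is $\gtrsim\eta$ at $p$. By Proposition \ref{p:energy}, such points $p$ form a set of measure $O(\eta^{-2}\calE^2)=o(1)$.

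Assume then that $\dist(q,G(E))>\eps^2r_k$. In the notation of Lemma \ref{l:local}, choose $y\in X$ with $d(A\varphi(y),\Xi q)\lesssim\eps^4r$. If there were a point $y'\in E\cap B(y,\eps^3r)$, then (L2) and \eqref{e:Xi1} would give $d(G(y'),q)\lesssim\eps^{9/4}r$, contrary to the assumption. So $B(y,\eps^3r)$ misses $E$. By (L3), this ball lies in $X_0$, and $G$ maps it into $B(q,r)$. By (L3), (L5), and doubling, it has measure at least $c(\eps)r^Q$. Thus the maximal function of $G_\sharp(\mu|_{X_0\setminus E})$ is $\gtrsim c(\eps)$ at $p$. By (A2), such points $p$ form a set of measure $O(\kappa/c(\eps))$.

Choosing $\eps$ and then $\kappa$ small, we find that $S_N:=\{p\in B(0,\frac12):\rho(p)=r_N\}$ has $|S_N|\gtrsim1$. Let
\[
K_N:=\{x\in E:\dist(G(x),S_N)\leq r_N\}.
\]
This set is compact. By \eqref{e:coarse},
\begin{equation}\label{e:final}
d(G(x),G(x'))+r_N\sim d_X(x,x')+r_N,\qquad x,x'\in K_N.
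\end{equation}
The set $S_N$ contains $\gtrsim r_N^{-Q}$ points $p_i$ which are $10r_N$-separated. By (L5), $\nu(B(p_i,2r_N))\gtrsim r_N^Q$. By \eqref{e:active} and (L3), the preimages of these disjoint balls lie within $Cr_N$ of $K_N$. So, the $Cr_N$-neighbourhood of $K_N$ has measure $\gtrsim1$.

Finally, let $N\to\infty$. The map $G$ depends on $N$, but the constants do not. Along a subsequence, the graphs of $G|_{K_N}$ converge in the Hausdorff metric of $E\times B(0,1)$. By \eqref{e:final}, the limit is the graph of a bilipschitz map on a compact set $K\subset E$. Every neighbourhood of $K$ has measure $\gtrsim1$, so $\mu(K)>0$. This proves Proposition \ref{p:unit}, and hence Theorem \ref{main}.
\end{proof}

\subsection{Application to the measure contraction property}
Let $X$ satisfy $\mathrm{MCP}(K,N)$, where $N$ now has its usual meaning. Then $X$ is geodesic and doubling \cite{Ohta}. It supports a local Poincar\'e inequality \cite{EB}, so it is a differentiability space. The definition in \cite{Ohta} also gives the following. For a ball $B$ and a point $y$, there is a measure on constant speed geodesics $\gamma\colon[0,1]\to X$ ending at $y$, under which $\gamma(0)$ has distribution $\mu|_B$, and $\gamma(t)$ has distribution at most $(1+o(1))\mu$. Here $o(1)\to0$ as $t$ and the diameter of $B\cup\{y\}$ tend to zero.

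\begin{proof}[Proof of Theorem \ref{mainMCP}]
Let $(U,\pi)$ be a chart of positive measure and dimension $k$. By Theorem \ref{main} and Lemma \ref{l:linear}, it suffices to show that $k\geq2n$. By (D2) and Lemma \ref{l:linear}, the norms $\|\cdot\|_x$ are Euclidean, and $\Lip f(x)$ is the dual norm of $Df(x)$. Write $\langle\cdot,\cdot\rangle_x$ for the dual inner product.

Let $f_y=d_X(y,\cdot)$. Since $X$ is geodesic, $Df_y$ has norm $1$ almost everywhere on $U$. Let $\gamma$ be a unit speed geodesic towards $y$. Then $\|(\pi\circ\gamma)'\|\leq1$ and $Df_y\cdot(\pi\circ\gamma)'=-1$, so
\begin{equation}\label{e:ray}
(f\circ\gamma)'=-\langle Df,Df_y\rangle_{\gamma(t)}
\end{equation}
at almost every time when $\gamma(t)\in U$ and the derivatives involved exist.

Fix a density point $x$ of $U$ at which (T) holds, and let $\langle\cdot,\cdot\rangle$ be the inner product of $\|\cdot\|_{d_x}$. Let $\delta>0$ be small. Take $r$ so small that there is a $\kappa$-approximation $\varphi$ at $(x,r)$ with $\kappa\ll\delta^2$. For a unit vector $e$, choose $y_e$ with $\varphi(y_e)$ within $\kappa$ of $(\delta^{-2}e,0)$, and put $f_e=f_{y_e}$. By \eqref{e:busemann} below,
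\[
f_e=\text{constant}-r\langle e,z\circ\varphi\rangle+O(\delta^2r)\quad\text{on }B(x,2r).
\]
Follow the geodesics from $B=B(x,r)$ towards $y_{e'}$ for times $t\leq\delta^3$, so for a length $(1+O(\delta^2))\delta r$. The function $f_{e'}$ drops by this length, which forces $z\circ\varphi$ to move by $\delta e'+O(\delta^{3/2})$. So $f_e$ drops by $\delta r(\langle e,e'\rangle+o(1))$ as $\delta\to0$. The distributions of $\gamma(t)$ have mass $\mu(B)$, are at most $(1+o(1))\mu$, and are supported in $B(x,(1+2\delta)r)$. By (T), they differ from $\mu|_B$ by $o(1)\mu(B)$ in total variation. Integrating \eqref{e:ray}, we get
\[
\frac1{\mu(B)}\int_{B\cap U}\langle Df_e,Df_{e'}\rangle_y\,d\mu(y)=\langle e,e'\rangle+o(1).
\]
Let $e_1,\ldots,e_{2n}$ be orthonormal, and let $e=(e_i+e_j)/\sqrt2$ with $i\neq j$. Expanding the square, we see that $Df_e-(Df_{e_i}+Df_{e_j})/\sqrt2$ has mean square $o(1)$ on $B\cap U$. All three covectors have norm $1$ pointwise, so $|\langle Df_{e_i},Df_{e_j}\rangle_y|$ has mean $o(1)$. Hence $Df_{e_1},\ldots,Df_{e_{2n}}$ are linearly independent at some point of $U$, and $k\geq2n$.
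\end{proof}

\appendix

\section{Interpolation by contact maps}\label{a:interp}

\begin{proof}[Proof of Lemma \ref{l:interp}]
We first interpolate by moving least squares \cite{LS}. Fix a smooth function $\varpi\geq0$ which is supported in $B(0,1)$, positive near $0$, and invariant under the compact group of isometries fixing $0$. Given $p$, let $\ell_p$ be the Euclidean affine map of $\R^{2n+1}$ minimising
\[
\sum_i\varpi(p^{-1}a_i)|\ell(a_i)-b_i|^2,
\]
if the minimiser is unique, and put $\Theta(p)=\ell_p(p)$. The problem is solved one coordinate at a time. Hence $\Theta(p)=\sum_i\gamma_i(p,a)b_i$, with scalar weights which vanish unless $a_i\in B(p,1)$, and which satisfy $\sum\gamma_i=1$ and $\sum\gamma_ia_i=p$. By (H1), $\gamma_i(\tau p,\tau a)=\gamma_i(p,a)$ for isometries $\tau$. So, replacing $(a,b)$ by $(\tau a,Ab)$ replaces $\Theta$ by $A\Theta\tau^{-1}$.

Let $p\in B(0,17)$. If $s_0$ is small, a set which is $3s_0$-dense near $p$ contains points close to the vertices of a fixed simplex, translated by $p$, on which the weight is positive. The normal equations are then uniformly invertible. If the set is also $s_0/3$-separated, it has boundedly many points. So the weights $\gamma_i$ are smooth in $(p,a)$, with uniformly bounded derivatives. In the situation of (ii), $\|\Theta-\id\|_{C^5(B(0,17))}\lesssim\sigma$. In the situation of (iii), $\Theta$ changes by $O(\sigma')$ in this norm.

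We then make $\Theta$ contact by Moser's method, as in \cite[Theorem 2.2.2]{Geiges}. Put
\[
\alpha:=\frac{\Theta^*\theta}{(\Theta^*\theta)(T)},\qquad \theta_s:=\theta+s(\alpha-\theta),\quad 0\leq s\leq1.
\]
Where the $\theta_s$ are contact forms, there is a unique vector field $Y_s\in\ker\theta_s$ such that $\iota_{Y_s}d\theta_s+\alpha-\theta$ vanishes on $\ker\theta_s$. If $\Phi_s$ is its flow, then $\frac{d}{ds}\Phi_s^*\theta_s$ is a multiple of $\Phi_s^*\theta_s$. So $\Phi_1^*\alpha$ is a multiple of $\theta$. Define $\calT_{a,b}(p):=\Theta(\Phi_1(p))$, provided that the trajectory of $p$ exists and stays in $B(p,1)$.

The form $\alpha$ is unchanged when $\Theta$ is composed on the left with an affine map. An isometry multiplies $\theta$ and $T$ by the same sign, so it transports $Y_s$ to the corresponding vector field. This proves (i). In the situation of (ii), $\alpha-\theta$ is $O(\sigma)$ in $C^4$, so $Y_s$ is $O(\sigma)$ in $C^3$. In the situation of (iii), $Y_s$ changes by $O(\sigma')$. Now (ii) and (iii) follow from the standard estimates for flows.
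\end{proof}

\section{Submetries from \texorpdfstring{$\He^n$}{Hn} onto normed spaces}\label{a:linear}

We use two standard facts about the sub-Riemannian distance $d_*$ of an inner product $\langle\cdot,\cdot\rangle_*$ on $\R^{2n}$. First, the only isometric copies of $\R$ through $0$ are the horizontal lines, since all other geodesics have bounded $z$-projection. Second, if $|e|_*=1$, then uniformly for $p$ in a bounded set,
\begin{equation}\label{e:busemann}
d_*(p,(se,0))=s-\langle z(p),e\rangle_*+O(1/s)\quad\text{as }s\to\infty.
\end{equation}
The lower bound in \eqref{e:busemann} follows by projecting to $\R^{2n}$. For the upper bound, a segment of length about $s$ can be made to sweep any symplectic area $O(s)$ by bending it a distance $O(1)$, which adds $O(1/s)$ to its length.

\begin{proof}[Proof of Lemma \ref{l:linear}]
For positive integers $j$, we have $(z,t)^j=\delta_j(z,t/j)$, so $d(0,(z,t/j))\leq d(0,(z,t))$. Letting $j\to\infty$ gives $\|z\|_d\leq d(0,(z,t))$. Hence $z$ maps $B(0,1)$ onto $\{\|z\|_d\leq1\}$.

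By Pansu's theorem, $P$ has a differential $(z,t)\mapsto\nabla P(p)z$ at almost every $p$. As a limit of submetries, this differential is a submetry. So $\nabla P(p)$ maps $\{\|z\|_d\leq1\}$ onto the unit ball of $\|\cdot\|$, which is the first claim.

Let $k=2n$. After a linear change of the target, $\|\cdot\|=\|\cdot\|_d$, and $\nabla P$ is almost everywhere a linear isometry of this norm. Let $|\cdot|_*$ be the Euclidean norm whose unit ball is the ellipsoid of least volume containing the unit ball of $\|\cdot\|$. Then $|\cdot|_*\leq\|\cdot\|$, and the vectors $e$ with $|e|_*=\|e\|=1$ span $\R^{2n}$. By the uniqueness of the ellipsoid, $\nabla P$ is almost everywhere orthogonal for $|\cdot|_*$. Therefore $P$ is $1$-Lipschitz from $d_*$ to $|\cdot|_*$.

Fix such a vector $e$. Since $P$ is a submetry, we can lift the line $s\mapsto se$ in small steps. By the Arzel\`a--Ascoli theorem, we get a curve $\gamma\colon\R\to\He^n$ which is $1$-Lipschitz for $d$, with $\gamma(0)=0$ and $P(\gamma(s))=se$. The curve is horizontal, and $|(z\circ\gamma)'|_*\leq\|(z\circ\gamma)'\|\leq1$. So $\gamma$ is also $1$-Lipschitz for $d_*$.

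The function $g=\langle P,e\rangle_*$ is $1$-Lipschitz for $d_*$, and $g(\gamma(s))=s$. Thus $\gamma$ is an isometric copy of $\R$, and $\gamma(s)=(se',0)$ for some unit vector $e'$. For all $s>0$,
\[
s-d_*(p,\gamma(s))\leq g(p)\leq-s+d_*(p,\gamma(-s)).
\]
By \eqref{e:busemann}, both sides tend to $\langle z(p),e'\rangle_*$. So $g$ is linear. Since the vectors $e$ span $\R^{2n}$, the map $P$ is linear, and it equals its differential.
\end{proof}

\end{document}
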